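\documentclass[11pt, letterpaper]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\At}{\mathsf{A}}
\newcommand{\Su}{\mathsf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\even}{\mathrm{even}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\wY}{\widetilde{Y}}
\newcommand{\wtau}{\tilde{\tau}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
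\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

\title[Quantum cohomology of singular varieties]{Quantum cohomology of singular varieties and projective duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define the big quantum cohomology of a projective variety with arbitrary singularities. It is a distinguished summand of the quantum cohomology of a resolution, and up to analytic continuation it is independent of the resolution. We then prove an analogue of homological projective duality for quantum cohomology, valid for every projective variety. As an application, we show that the quantum cohomology of a general linear section of a determinantal or Pfaffian variety is carried by its intersection cohomology, and that it satisfies the genus-zero dualities predicted by gauge theory in all ranks.
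\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Gauged linear sigma models with non-abelian gauge group lead to varieties defined by rank conditions on matrices. Unitary groups give determinantal varieties \cite{JKL}, and symplectic groups give Pfaffian varieties \cite{HT, Hori}. Combining a Seiberg-like duality \cite{BPZ, Hori} with a change of phase, one is led to expect that a linear section of such a variety has the same Gromov--Witten theory as the orthogonal section of the projectively dual variety.

Outside low dimensions these varieties are singular, so this expectation is not yet a mathematical statement. One response is to choose a resolution. Priddis, Shoemaker and Wen \cite{PSW} do this for determinantal varieties, and compare the $I$-functions of the PAX and PAXY models, which are two presentations of one resolution. But different resolutions generally have different Betti numbers, and Pfaffian varieties generally have no crepant resolution to prefer. For them, the expectation has been tested on other invariants, such as stringy Hodge numbers \cite{BL, Han} and noncommutative resolutions \cite{RS}.

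This leaves two questions. What is the quantum cohomology of a singular variety? How does it change under projective duality? In this paper we answer both in genus zero, for all projective varieties.

\subsection{The connection to atoms}

At a generic parameter, the quantum $D$-module of a smooth projective variety splits into factors indexed by the primitive idempotents of the quantum product. Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} identify these factors along Iritani's blow-up formula \cite{Iri} and call the resulting classes \emph{atoms}.

Our main tool is a relative version. For a morphism $Y \to S$ we count only the curves contained in fibers, and obtain a free abelian group $\At(S)$ whose basis consists of the \emph{atoms over $S$}. We construct pushforwards, transversal pullbacks and products on these groups. Each takes atoms to sums of atoms, and this positivity drives the proofs.

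The group $\At(\pt)$ is a ring, whose unit $\one$ is the quantum cohomology of a point. Every smooth projective $Y$ has a class $\QH(Y) \in \At(\pt)$. An equality between two sums of atoms in $\At(\pt)$ implies that the corresponding factors of big quantum $D$-modules can be paired off, with each pair joined by a finite chain of analytic continuations and isomorphisms (Remark~\ref{r.meaning}). As in \cite{KKPY}, continuation takes place over a non-archimedean field, so no convergence hypothesis is needed. We write $\Gamma \colon \At(S) \to \At(\pt)$ for the pushforward.

\subsection{Gromov--Witten theory of singular varieties}

\begin{theorem}[Theorem~\ref{t.principal}]\label{t.intro1}
Let $X$ be an irreducible closed subvariety of a smooth projective variety $S$, and let $f \colon Y \to X$ be a projective resolution.
\begin{enumerate}
\item Exactly one atom $a_X$ of $Y$ over $S$ has dimension $\dim X$, in the sense of Section~\ref{ss.dim}. It does not depend on $Y$.
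\item The class $\QH(X) := \Gamma(a_X)$ depends only on $X$, and is a summand of $\QH(Y)$.
\item If $K_Y$ is $f$-nef, for instance if $f$ is crepant, then $\QH(X) = \QH(Y)$.
\item The state space of $a_X$ contains the intersection cohomology $\IH^*(X)$ as a direct summand.
\end{enumerate}
\end{theorem}

The use of weak factorization here is modeled on \cite{KKPY}. Fiberwise quantum products appear for symplectic resolutions in \cite{BMO} and for conic bundles in \cite{CKPZ}. For conical symplectic resolutions, a relation between quantum cohomology and the intersection cohomology of the singular cone was proposed by McBreen and Proudfoot \cite{MP}.

\subsection{Projective duality for quantum cohomology}

Let $P = \PP(V)$ and $P^\vee = \PP(V^\vee)$, with $\dim V = N+1$. An atom over $P$ is \emph{constant} if it is pulled back from a point. If $X \subsetneq P$, then $a_X$ is not constant. For $a, b \in \At(P)$, let $\langle a, b\rangle \in \At(\pt)$ denote the intersection of $a$ with a general translate of $b$. For smooth subvarieties this is the quantum cohomology of their intersection. The following is the main result of the paper.

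\begin{theorem}[Theorem~\ref{t.duality}]\label{t.intro2}
The universal hyperplane section of a non-constant atom $a$ over $P$ contains exactly one non-constant atom $a^\natural$ over $P^\vee$, and $a^{\natural\natural} = a$. Moreover:
\begin{enumerate}
\item There is a sum of atoms $\zeta(a) \in \At(\pt)$ with $\Gamma(a) + \Gamma(a^\natural) = (N+1)\zeta(a)$.
\item For a general subspace $L \subset V$ of codimension $d$,
\[
\Gamma\big(a|_{\PP(L)}\big) - \Gamma\big(a^\natural|_{\PP(L^\perp)}\big) = \Gamma(a) - d\,\zeta(a).
\]
\item For non-constant atoms $a$ and $b$,
\[
\langle a, b\rangle - \frac{\Gamma(a)\Gamma(b)}{N+1} = \langle a^\natural, b^\natural\rangle - \frac{\Gamma(a^\natural)\Gamma(b^\natural)}{N+1}.
\]
\end{enumerate}
\end{theorem}

This is a counterpart of Kuznetsov's homological projective duality \cite{Kuz}, with $\zeta(a)$ in the role of the first block of a Lefschetz decomposition. Here no such decomposition has to be chosen. Part (3) corresponds to the categorical Pl\"ucker formula of Jiang, Leung and Xie \cite{JLX}. The proof adapts Brylinski's inversion formula for the Radon transform of perverse sheaves \cite{Bry}.

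\subsection{Seiberg-like duality for determinantal and Pfaffian varieties}

Let $V$ be either $\Hom(\CC^m, \CC^n)$ with $m \geq n$, or $\Lambda^2 \CC^m$ with $n = \lfloor m/2 \rfloor$. Let $X_k \subset P$ and $X'_k \subset P^\vee$ be the loci of matrices of rank at most $k$ in the first case, and at most $2k$ in the second.

\begin{theorem}[Theorem~\ref{t.matrices}]\label{t.intro3}
Let $1 \leq k \leq n-1$, and let $L \subset V$ be a general subspace of codimension $d$. Set $X = X_k \cap \PP(L)$ and $X' = X'_{n-k} \cap \PP(L^\perp)$. The state spaces of $\QH(X)$ and $\QH(X')$ are $\IH^*(X)$ and $\IH^*(X')$, and
\[
\QH(X) - \QH(X') = \binom{n}{k}\Big(\frac{k \dim V}{n} - d\Big)\cdot \one.
\]
\end{theorem}

The right side vanishes in the Calabi--Yau cases, namely square matrices with $d = kn$ and skew-symmetric matrices of odd size with $d = km$. The skew-symmetric case $(m,k,d) = (7,1,7)$ is the pair of smooth threefolds studied by R{\o}dland \cite{Rod} and Tj{\o}tta \cite{Tjo}. In general both $X$ and $X'$ are singular.

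In Section~\ref{s.relative} we construct the groups $\At(S)$. Sections~\ref{s.singular}, \ref{s.duality} and \ref{s.matrices} prove the three theorems in order. We make no claim about higher genus.

\section{Relative quantum cohomology}\label{s.relative}

In this section we define atoms over a base and construct the operations on them.

Varieties are over $\CC$, and the bases $S$, $S'$, $T$ are smooth, connected and projective. Fix a complete algebraically closed non-archimedean field $\KK \supset \CC$ whose valuation is nontrivial but trivial on $\CC$, such as the completed field of Puiseux series. Analytic spaces are rigid analytic over $\KK$, and points are $\KK$-points.

\subsection{Summands}

Let $f \colon Y \to S$ be a morphism from a smooth connected projective variety, and let $H$ be ample on $S$. Call $v \in H^2(Y, \RR)$ \emph{$f$-positive} if, for $n \gg 0$, the class $v + nf^*H$ is positive on the nonzero elements of the closed cone of curves of $Y$. Such classes form an open convex cone.

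A \emph{parameter} is a pair $p = (q, \tau)$ with
\[
q \in \Hom\big(H_2(Y, \ZZ)/\text{torsion}, \KK^*\big), \qquad \tau = \sum_{k \neq 1} \tau_k, \quad \tau_k \in H^{2k}(Y, \KK).
\]
Let $\val \tau_k$ be the least valuation of a coordinate of $\tau_k$ in a complex basis. For $t \in \RR$, we call $p$ \emph{$t$-admissible} if
\[
\val q + t\,c_1(Y) \text{ is $f$-positive}, \qquad \val \tau_k > t(k-1) \text{ for all } k \geq 2.
\]
For a given $p$, these $t$ form an open interval. Let $D(Y/S)$ be the smooth analytic space of parameters that are admissible for some $t$. The \emph{relative quantum product} on $H^*(Y, \KK)$ is
\[
\alpha \star_p \alpha' = \sum_{f_*\beta = 0} \sum_{n \geq 0} \frac{q(\beta)}{n!} \ev_{1*}\Big(\ev_2^*\alpha \, \ev_3^*\alpha' \prod_{i=4}^{n+3} \ev_i^*\tau \cap [\Mbar_{0,n+3}(Y, \beta)]^{\mathrm{vir}}\Big).
\]
Consider a monomial of class $\beta$ and degree $m_k$ in $\tau_k$ that occurs in a given structure constant. The dimension axiom fixes $c_1(Y) \cdot \beta - \sum (k-1)m_k$. Up to a constant, the valuation of the monomial is therefore at least
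\begin{equation}\label{e.val}
(\val q + t\,c_1(Y)) \cdot \beta + \sum_{k \geq 2} m_k\big(\val \tau_k - t(k-1)\big).
\end{equation}
Hence $\star_p$ is analytic on $D(Y/S)$. It is associative because the contracted classes form a face of the effective monoid.

The group $\KK^*$ acts by $\lambda \cdot (q, \tau) = (q\lambda^{c_1(Y)}, \sum \lambda^{1-k}\tau_k)$, which shifts $t$ by $-\val \lambda$. Scaling $H^{2k}(Y, \KK)$ by $\lambda^{-k}$ carries $\star_p$ to $\star_{\lambda \cdot p}$ on even cohomology. We call this \emph{rescaling}. The $0$-admissible parameters form a connected space, so $D(Y/S)$ is connected.

\begin{definition}
A \emph{summand} of $Y$ over $S$ is a pair $s = (p, e)$, where $p \in D(Y/S)$ and $e \in H^{\even}(Y, \KK)$ is idempotent for $\star_p$. Its \emph{state space} is $e \star_p H^*(Y, \KK)$, and its \emph{rank} is the dimension of this space. Let $\Su(Y/S)$ be the abelian group generated by summands, subject to the following relations.
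\begin{enumerate}
\item $(p, e + e') = (p, e) + (p, e')$ whenever $e \star_p e' = 0$.
\item If $(p, e)$ varies analytically over a connected affinoid, then its class is constant.
\end{enumerate}
We write $[Y]$ or $[Y \to S]$ for the class of $(p, 1)$. A summand of a disconnected variety is read as the sum of its restrictions to the components.
\end{definition}

Let $\Sigma \to D(Y/S)$ be the reduced spectrum of the family of algebras $(H^{\even}(Y, \KK), \star_p)$. It is finite, and each irreducible component surjects onto $D(Y/S)$. Its points are the summands with $e$ primitive. We call such a summand \emph{simple} if $\Sigma \to D(Y/S)$ is \'etale there. We call $p$ \emph{generic} if all points over it are simple. Generic parameters form a dense Zariski open set.

\begin{lemma}\label{l.free}
The group $\Su(Y/S)$ is free, with one basis element for each irreducible component of $\Sigma$. That element is the class of any simple summand on the component. Every summand is a sum of basis elements.
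\end{lemma}

\begin{proof}
Idempotents extend to small polydiscs by Hensel's lemma. So any summand can be moved to a generic parameter, where it is a sum of simple ones. The simple points of a component $\Sigma_c$ form a Zariski open subset of an irreducible analytic space, which is connected \cite{Con}. They therefore have the same class.

To prove independence, let $U \subset D(Y/S)$ be a connected affinoid containing $p$. Over the fraction field of $\cO(U)$, the components of $\Sigma|_U$ contained in $\Sigma_c$ determine an idempotent $\epsilon_c$. Choose $0 \neq \delta \in \cO(U)$ such that $\delta\epsilon_c$ is regular. Taylor expansion at $p$, in coordinates $x$ given by $\log q$ and $\tau$, embeds $\cO(U)$ in $\KK[\![x]\!]$. The idempotent $e$ lifts uniquely to $\hat e$ over $\KK[\![x]\!]$. Define
\[
n_c(p, e) = \tr\big(\epsilon_c \star \hat e \star (-) \mid H^{\even}\big).
\]
This is the trace of an idempotent operator, hence an integer, and it is additive in $e$.

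Suppose $(p, e)$ varies over an irreducible reduced affinoid $\Omega$ mapping to $U$. The same construction over the domain $\cO(\Omega)[\![x]\!]$ gives $\tr(\delta\epsilon_c \star \hat e) = n\delta$ for a single integer $n$. At each point of $\Omega$ the Taylor series of $\delta$ is nonzero, so $n_c = n$ there. A connected affinoid family is covered by finitely many such pieces. Thus $n_c$ is defined on $\Su(Y/S)$. On a simple summand it is nonzero exactly when the summand lies on $\Sigma_c$.
\end{proof}

\subsection{Three operations}\label{ss.operations}

\subsubsection*{Pullback}
Let $g \colon T \to S$ be transversal to $f$, and let $\pr \colon Y_T = Y \times_S T \to Y$ be the projection. The moduli space of stable maps to fibers of $Y_T \to T$ is the base change of the one for $Y \to S$. On $Y_T$ there is an exact sequence
\[
0 \to T_{Y_T} \to T_Y \oplus T_T \to T_S \to 0.
\]
Along a genus-zero curve in a fiber, $T_T$ and $T_S$ are trivial and have no $H^1$. The two obstruction theories are therefore compatible over $g$, and $g^!$ takes one virtual class to the other \cite{BF, KKP}. It follows that $\pr^*$ intertwines $\star_p$ with $\star_{\pr^*p}$. For the same reason it intertwines the fundamental solutions formed from descendants in contracted classes.

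The variety $Y_T$ is closed in $Y \times T$, and $c_1(Y_T) - \pr^*c_1(Y)$ comes from $T$. So $\pr^*p$ is $t$-admissible if $p$ is. We set $g^*(p, e) = (\pr^*p, \pr^*e)$.

\subsubsection*{Product}
Let $(p, e)$ and $(p', e')$ be summands of $Y \to S$ and $Y' \to S'$. Rescale the second so that both are admissible for a common $t$. The parameter $p \times p' = (qq', \tau \otimes 1 + 1 \otimes \tau')$ is then admissible for $Y \times Y' \to S \times S'$. By the K\"unneth formula \cite{KM, Beh}, its quantum product and its fundamental solution are the tensor products of those of the factors. We set
\[
(p, e) \times (p', e') = (p \times p', e \otimes e').
\]
The allowed rescalings form an annulus, so the class does not depend on the choice.

\subsubsection*{Pushforward}
Let $h \colon S \to S'$ be a morphism. Call a character $\chi$ of $H_2(S, \ZZ)/\text{torsion}$ \emph{$n$-deep} if $\val \chi - nH$ is $h$-positive. The $n$-deep characters form a connected space. For $n \gg 0$ the parameter $\chi p = (q \cdot f^*\chi, \tau)$ lies in $D(Y/S')$. By \eqref{e.val}, the product $\star_{\chi p}$ relative to $S'$ tends to the product $\star_p$ relative to $S$ as $n \to \infty$. The convergence is uniform in $\chi$, and uniform for $p$ in an affinoid.

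By Hensel's lemma, for $n \gg 0$ there is a unique idempotent $e_\chi$ of $\star_{\chi p}$ close to $e$, and it depends analytically on all the data. We set $h_*(p, e) = (\chi p, e_\chi)$. Its class does not depend on $\chi$.

\medskip

Each operation is additive and takes analytic families to analytic families, after passing to a finite affinoid cover. So all three are defined on the groups $\Su$. They send the classes $[Y]$ to the classes of the corresponding varieties.

\begin{lemma}\label{l.formal}
Pullback and pushforward are functorial. The product is associative and commutative, commutes with both, and satisfies $s \times [T \to T] = \pr_S^*s$.

Suppose $g' \colon T' \to S'$ is transversal to $h$ and to $hf$. Let $T = S \times_{S'} T'$, with projections $g \colon T \to S$ and $h' \colon T \to T'$. Then $g'^*h_*s = h'_*g^*s$.
\end{lemma}

\begin{proof}
The statements not involving pushforward follow from the definitions.

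For base change, note that $g^*\chi$ is deep for $h'$ if $\chi$ is deep for $h$. The pullback of $e_\chi$ is an idempotent close to the pullback of $e$, so the uniqueness in Hensel's lemma applies. The same uniqueness gives $(e \otimes e')_\chi = e_\chi \otimes e'$.

For a second morphism $S' \to S''$, choose $\chi$ first and then a sufficiently deep $\chi'$ on $S'$. Then $\chi \cdot h^*\chi'$ is deep for the composite, and $(e_\chi)_{\chi'}$ is close to $e$.
\end{proof}

\subsection{The blow-up formula}

Let $b \colon \wY \to Y$ be the blow-up along a smooth subvariety $i \colon Z \to Y$ of pure codimension $r \geq 2$. Let $Q$ be the Novikov variable of $Y$, and replace those of $\wY$ and $Z$ by $Q^{b_*\beta}$ and $Q^{i_*\beta}$. Write $M_Y(\tau) = \id + O(z^{-1})$ for the fundamental solution, normalized so that $M_Y(\tau)1 = 1 + \tau/z + \cdots$ is the $J$-function.

The following is \cite[Theorem~5.18, Corollary~1.2 and Section~5.8]{Iri}, with the variable $\mathfrak q$ of the exceptional line set to $1$. Parts (2) and (3) are also summarized in \cite[Section~3]{IriNotes}.

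\begin{theorem}[Iritani]\label{t.iritani}
There is a parity-preserving formal change of variables
\[
u(\wtau) = (\tau, \varsigma_1, \dots, \varsigma_{r-1}) \in \big(H^*(Y) \oplus H^*(Z)^{\oplus (r-1)}\big)[\![Q, \wtau]\!], \qquad \wtau \in H^*(\wY),
\]
with complex coefficients and the following properties.
\begin{enumerate}
\item The differential $du$ is a ring isomorphism
\[
(H^*(\wY), \star_{\wtau}) \cong (H^*(Y), \star_\tau) \oplus \bigoplus_j (H^*(Z), \star_{\varsigma_j}).
\]
The map $u$ is covered by an isomorphism $\Psi$ of quantum $D$-modules, formal in $z$.
\item Identify $H^*(\wY)$ additively with $H^*(Y) \oplus H^*(Z)^{\oplus (r-1)}$ in the standard way. The values $u^\circ$ and $\Psi^\circ$ at $Q = \wtau = 0$ are given by universal formulas involving only $i^*$, $i_*$, cup products and the Chern classes of $N_{Z/Y}$.
\item Write $u = u^\circ + x$, and set
\[
G(x) = (\Psi^\circ)^{-1} \circ e^{-u^\circ/z}\big(M_Y \oplus M_Z^{\oplus (r-1)}\big)(u^\circ + x) \circ \Psi^\circ,
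\]
an element of $\End H^*(\wY)(\!(z)\!)[\![Q, x]\!]$. Factor it as $G = G_-G_+$, where $G_- = \id + O(z^{-1})$, the factor $G_+$ has no negative powers of $z$, and both equal $\id$ at $Q = x = 0$. Then the inverse of $u$ is determined by
\[
G_-(x)1 = 1 + \wtau/z + O(z^{-2}).
\]
\end{enumerate}
\end{theorem}

Setting $\mathfrak q = 1$ is allowed because all the series in \cite{Iri} are homogeneous and $\mathfrak q$ has nonzero degree. We allow $Z$ to be disconnected. Connectedness plays no role in the proof in \cite{Iri}, provided one uses the same variable for the exceptional lines over all components.

Now let $Y$ lie over $S$, and set $Q^\beta = 0$ whenever $f_*\beta \neq 0$. A \emph{comparison point} consists of a character $Q$ with $\val Q$ $f$-positive and a class $\wtau \in H^{\even}(\wY, \KK)$ with $\val \wtau > 0$. The series $u$, $du$ and $(du)^{-1}$ converge there.

By the divisor equation, we absorb the $H^2$-components of $\wtau$, $\tau$ and $\varsigma_j$ into the characters $b^*Q$, $Q$ and $i^*Q$. Each coordinate is a complex number plus an element of positive valuation, so its exponential is defined. We obtain parameters $\tilde p$, $p$ and $p_j$. The first is $t$-admissible for all small $t > 0$, because $c_1(\wY)$ is $b$-ample. The others are $t$-admissible for all small $t < 0$, because $\val u \geq 0$.

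If $e$ is an idempotent at $\tilde p$ and $du(e) = (e_0, e_1, \dots, e_{r-1})$, we have the \emph{blow-up relation}
\begin{equation}\label{e.relation}
(\tilde p, e) = (p, e_0) + \sum_{j=1}^{r-1} (p_j, e_j).
\end{equation}

\subsection{Atoms over a base}

\begin{definition}
Let $\At(S)$ be the quotient of $\bigoplus_{Y \to S} \Su(Y/S)$ by isomorphisms over $S$ and by all relations \eqref{e.relation}. An \emph{atom} over $S$ is the class of a simple summand. A sum of atoms is called \emph{effective}.
\end{definition}

The rank is well defined on $\At(S)$. Taking $e = 1$ in \eqref{e.relation} gives
\begin{equation}\label{e.blowup}
[\wY] = [Y] + (r-1)[Z].
\end{equation}

\begin{proposition}\label{p.basis}
The atoms form a basis of $\At(S)$, and every summand is effective.
\end{proposition}

\begin{proof}
For fixed $Q$, the comparison points form an open ball in $D(\wY/S)$. By Theorem~\ref{t.iritani}(1), the maps $\wtau \mapsto p$ and $\wtau \mapsto p_j$ are smooth on this ball. Over the ball, the spectrum $\Sigma$ of $\wY$ is the disjoint union of the pullbacks of the spectra of $Y$ and $Z$ along these maps. So a primitive idempotent of $\wY$ is simple if and only if its image is.

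After moving $\wtau$ slightly to make $\tilde p$ generic, any relation \eqref{e.relation} thus becomes a sum of relations that each identify two simple summands. The result follows from Lemma~\ref{l.free}.
\end{proof}

\begin{remark}\label{r.meaning}
Let $S = \pt$. Near any parameter, the quantum $D$-module of $Y$ is a product of factors indexed by the eigenvalues of multiplication by the Euler field \cite{HYZZ}. On a dense Zariski open set these eigenvalues separate the primitive idempotents, since the flow along an idempotent translates its own eigenvalue and fixes the others. So a simple summand in general position determines a germ of $D$-module, whose fiber is its state space.

By the proof above, two such summands define the same atom exactly when they are joined by finitely many steps of two kinds. The first kind moves along a component of some $\Sigma$, and continues the germ analytically. The second applies Theorem~\ref{t.iritani} or an isomorphism of varieties, and replaces the germ by an isomorphic one. This is the kind of equivalence used in \cite{KKPY}, with all even parameters allowed.
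\end{remark}

\begin{proposition}\label{p.natural}
Pushforward and product descend to the groups $\At$. If $g \colon T \to S$ is transversal to $Y$ and to $Z$, then the pullback of \eqref{e.relation} holds in $\At(T)$.
\end{proposition}

\begin{proof}
\emph{Pullback.} By transversality, $\wY_T$ is the blow-up of $Y_T$ along $Z_T$. Write $\iota$ for the pullback on the cohomology of $Y$, $Z$ or $\wY$, and use a subscript $T$ for the data of the new blow-up. The map $\iota$ commutes with every ingredient of Theorem~\ref{t.iritani}(2) and with the relative fundamental solutions. Hence $G_T(\iota x)\,\iota = \iota\, G(x)$, that is,
\[
G_{T,-}^{-1}\, \iota\, G_- = G_{T,+}\, \iota\, G_+^{-1}.
\]
The left side is $\iota + O(z^{-1})$, and the right side has no negative powers of $z$. So both equal $\iota$, and $\iota\, G_- = G_{T,-}\,\iota$.

Applying this to $1$ and using Theorem~\ref{t.iritani}(3) gives $u_T \circ \iota = \iota \circ u$. Differentiating gives $du_T \circ \iota = \iota \circ du$. The pullback of \eqref{e.relation} is therefore the blow-up relation for $\iota e$ at the pulled-back comparison point.

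\emph{Product.} Let $(p', e')$ be a summand of $Y' \to S'$, with $p' = (q', \tau')$. We may assume that $p'$ is $0$-admissible and $\tau'_0 = 0$. Its products with $\tilde p$, $p$ and $p_j$ then need no rescaling.

Consider the blow-up of $Y \times Y'$ along $Z \times Y'$. Its initial values are $u^\circ \otimes 1$ and $\Psi^\circ \otimes \id$. If we add $\tau'$ to every component of $x$, the K\"unneth formula shows that its matrix $G$ is
\[
G(x) \otimes M_{Y'}(\tau') = \big(G_-(x) \otimes M_{Y'}(\tau')\big)\big(G_+(x) \otimes \id\big).
\]
Its change of variables therefore sends $\wtau + \tau'$ to $(\tau + \tau', \varsigma_1 + \tau', \dots, \varsigma_{r-1} + \tau')$. The differential sends $e \otimes 1$ to $(e_j \otimes 1)_j$ and $1 \otimes e'$ to $(1 \otimes e')_j$. As it is multiplicative, it sends $e \otimes e'$ to $(e_j \otimes e')_j$. So the product of \eqref{e.relation} with $(p', e')$ is a blow-up relation.

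\emph{Pushforward.} If $\chi$ is $n$-deep and $n \gg 0$, then $(Q \cdot f^*\chi, \wtau)$ is a comparison point over $S'$. It gives a relation
\[
(\chi\tilde p, e_\chi) = (\chi p', e_0') + \sum_j (\chi p_j', e_j'),
\]
in which $p'$, $p'_j$ and $e'_j$ tend to $p$, $p_j$ and $e_j$ as $n \to \infty$. For large $n$, the point $p'$ lies in a fixed small polydisc around $p$ on which $e_0$ extends. The construction of $h_*$ is uniform on this polydisc, so $(\chi p', e'_0)$ represents $h_*(p, e_0)$. The other terms are treated in the same way.
\end{proof}

\begin{remark}\label{r.general}
Any identity in $\At(S)$ follows from finitely many relations, involving finitely many varieties. It can be pulled back along any morphism transversal to all of them. In particular, pullback along a smooth morphism is defined on all of $\At(S)$. By Kleiman's theorem \cite{Kle}, an identity over a projective space can be restricted to a general linear subspace.
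\end{remark}

For summands $s$ and $s'$ of transversal varieties over $S$, put $s \cdot s' = \Delta_S^*(s \times s')$. If $g \colon T \to S$ is transversal to the variety carrying $s$, then Lemma~\ref{l.formal} gives the projection formula
\begin{equation}\label{e.projection}
s \cdot [T \to S] = g_*g^*s.
\end{equation}

\section{Quantum cohomology of singular varieties}\label{s.singular}

In this section we prove Theorem~\ref{t.intro1}. We also show that the classes $[Y]$ satisfy the cut-and-paste relations, which will let us compute with them.

\subsection{Dimension and length}\label{ss.dim}

Fix a closed embedding of $S$ in a projective space. Pushforward along it changes neither the parameters nor the products. The \emph{dimension} of an atom is the largest $k$ such that its restriction to a general linear subspace of codimension $k$ is nonzero. This is well defined by Remark~\ref{r.general}. Every atom of $[Y]$ has dimension at most $\dim f(Y)$.

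\begin{lemma}\label{l.principal}
Suppose $f$ is birational onto its image. Counted with multiplicity, exactly one atom of $[Y]$ has dimension $\dim Y$. At a generic parameter it is given by the unique primitive idempotent whose component in $H^0(Y, \KK)$ is $1$.
\end{lemma}

\begin{proof}
A general linear subspace of codimension $\dim Y$ cuts out a nonempty finite set of reduced points of $Y$. Restriction to any of them is a unital ring homomorphism $(H^{\even}(Y, \KK), \star_p) \to \KK$, given by the component in $H^0$. It sends one primitive idempotent to $1$ and the others to $0$.
\end{proof}

By the decomposition theorem \cite{BBD}, $Rf_*\CC_Y$ is a direct sum of shifts of simple perverse sheaves. Let $\ell(f)$ be the number of summands.

\begin{lemma}\label{l.length}
The class $[Y]$ is a sum of at most $\ell(f)$ atoms.

Suppose $f$ is birational onto $X$. Then the state space of the atom in Lemma~\ref{l.principal} has $\IH^*(X, \KK)$ as a direct summand, as a $\ZZ/2$-graded module over $H^{\even}(X, \KK)$. If $[Y]$ is a sum of exactly $\ell(f)$ atoms, the two are isomorphic.
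\end{lemma}

\begin{proof}
As in \cite{BMO}, we lift quantum multiplication to a correspondence. For $\alpha$ even, put
\[
C_\alpha = \sum_{f_*\beta = 0} \sum_{n \geq 0} \frac{q(\beta)}{n!} (\ev_1, \ev_2)_*\Big(\ev_3^*\alpha \prod_{i=4}^{n+3} \ev_i^*\tau \cap [\Mbar_{0,n+3}(Y, \beta)]^{\mathrm{vir}}\Big).
\]
The stable maps lie in fibers of $f$, so $C_\alpha$ belongs to the convolution algebra $\mathcal E = H_{\even}(Y \times_S Y, \KK)$. It acts on $H^*(Y, \KK)$ as $\alpha \star_p (-)$, and $C_1$ is the diagonal. The WDVV relation holds in the homology of the moduli spaces themselves. Pushing it forward to $Y \times_S Y$ gives $C_\alpha \circ C_{\alpha'} = C_{\alpha \star_p \alpha'}$.

By \cite[Section~8.6]{CG}, we have $\mathcal E = \Ext^{\even}(Rf_*\CC_Y, Rf_*\CC_Y) \otimes \KK$. Modulo its nilpotent radical, this is the algebra of even endomorphisms of the multiplicity spaces in the decomposition theorem. Hence each idempotent of $\mathcal E$ is conjugate to the projection onto some of the $\ell(f)$ summands. For the idempotents $C_e$, with $e$ running over the primitive idempotents at a generic parameter, the numbers of summands are positive and add up to $\ell(f)$. This proves the bound.

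In the birational case, $C_e$ acts on the stalk at a general point of $X$ by the component of $e$ in $H^0$. If this is $1$, then $\IC(X)$ is among the summands belonging to $e$. If there are $\ell(f)$ primitive idempotents, it is the only one. Now take hypercohomology.
\end{proof}

\subsection{The principal atom}

\begin{theorem}\label{t.principal}
Let $X \subset S$ be an irreducible closed subvariety, and let $f \colon Y \to X$ be a projective resolution.
\begin{enumerate}
\item The unique atom $a_X$ of $[Y] \in \At(S)$ of dimension $\dim X$ does not depend on $Y$.
\item The class $\QH(X) = \Gamma(a_X)$ does not depend on $S$, and $\QH(Y) - \QH(X)$ is effective.
\item If $K_Y$ is $f$-nef, then $[Y] = a_X$.
\item The state space of $a_X$ contains $\IH^*(X, \KK)$ as a direct summand.
\end{enumerate}
\end{theorem}

We call $a_X$ the \emph{principal atom} of $X$. For a disjoint union of varieties we take the sum over the components.

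\begin{proof}
(1) Let $Y_1$ and $Y_2$ be two resolutions, both isomorphisms over a dense open set $U \subset X$. By weak factorization \cite[Theorem~0.1.1]{AKMW}, they are joined by blow-ups and blow-downs along smooth centers disjoint from $U$. Each intermediate variety is projective over $Y_1$ or $Y_2$, so it maps to $X$, and the centers map into $X \smallsetminus U$. By \eqref{e.blowup}, the difference $[Y_1] - [Y_2]$ involves only atoms of dimension less than $\dim X$. The claim follows from Proposition~\ref{p.basis} and Lemma~\ref{l.principal}.

(2) Given embeddings in $S_1$ and $S_2$, embed $X$ diagonally in $S_1 \times S_2$. The same curves of $Y$ are contracted over all three bases. So both projections push the principal atom forward to the principal atom, and $\Gamma(a_X)$ is the same in each case. The class $[Y] - a_X$ is effective, and so is its image under $\Gamma$.

(3) All contracted effective classes have $c_1(Y) \cdot \beta \leq 0$. By the dimension axiom, every term of $\alpha \star_p \alpha'$ then has degree at least $\deg \alpha + \deg \alpha'$. Classes of positive degree are nilpotent, so $1$ is a primitive idempotent.

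(4) This is part of Lemma~\ref{l.length}.
\end{proof}

\begin{example}
Let $A \colon E \to F$ be a generic map of bundles of ranks $m \geq n$ on a smooth projective variety $B$, with $E^\vee \otimes F$ globally generated. Suppose the locus $X$ where $A$ has rank at most $s$ is irreducible. It is resolved by the variety $Y \subset \Gr(s, F)$ of $s$-planes containing the image of $A$. Modulo classes from $B$, the canonical class of $Y$ is $m - n$ times the relative Pl\"ucker class. Hence $\QH(X) = \QH(Y)$. The PAX model of \cite{PSW}, which is built from the kernel of $A$, contains this theory as a summand.
\end{example}

\subsection{A motivic measure}

The next lemma is a form of the theorem of Iritani and Koto \cite{IK}. Since $\At(S)$ was defined using only blow-ups, we derive it from those relations.

\begin{lemma}\label{l.bundle}
If $E$ is a vector bundle of rank $r$ on $Y$, then $[\PP(E)] = r[Y]$ in $\At(S)$.
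\end{lemma}

\begin{proof}
We first show that $[\PP^k] = (k+1)\one$ in $\At(\pt)$. For $m \geq k+2$, the blow-up of $\PP^m$ along a linear $\PP^k$ is a toric Fano variety. Its small quantum ring is given by the relations
\[
\xi^{m-k} = q_1(h - \xi), \qquad h^{k+1}(h - \xi) = q_2,
\]
by \cite{Giv}. All $(q_1, q_2) \in (\KK^*)^2$ are admissible. Over this torus the spectrum is the smooth connected surface $h\xi(h - \xi) \neq 0$. It is generically \'etale over the torus, so the class of the blow-up is a multiple of a single atom of rank one. By \eqref{e.blowup}, both $[\PP^m]$ and $[\PP^k]$ are multiples of that atom. The case $k = 0$ shows that $[\PP^m]$ is a multiple of $\one$, and the claim follows.

For the lemma, it is enough by pushforward to take $S = Y$. Then $[Y]$ is an atom of dimension $\dim Y$, and $[Y \times \PP^{r-1}] = r[Y]$. The varieties $\PP(E)$ and $Y \times \PP^{r-1}$ are isomorphic over a dense open subset of $Y$. By weak factorization, their classes differ by atoms of smaller dimension. So $[\PP(E)]$ contains $r$ copies of $[Y]$. It contains nothing else by Lemma~\ref{l.length}, since the projection has length $r$.
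\end{proof}

\begin{proposition}\label{p.measure}
There is a homomorphism $\mu \colon K_0(\mathrm{Var}/S) \to \At(S)$ with $\mu(Y) = [Y]$ for all smooth projective $Y$. It commutes with pushforward and satisfies $\mu(F \times \mathbb A^1) = \mu(F)$.

If $U$ is a dense open subset of an irreducible closed $X \subset S$, then $\mu(U) - a_X$ involves only atoms of dimension less than $\dim X$.
\end{proposition}

\begin{proof}
By Bittner's theorem \cite[Theorem~5.1]{Bit}, $K_0(\mathrm{Var}/S)$ is generated by smooth projective varieties over $S$, with relations $\wY - \PP(N_{Z/Y}) = Y - Z$. These hold in $\At(S)$ by \eqref{e.blowup} and Lemma~\ref{l.bundle}. The next two properties can be checked on generators, using $[Y \times \PP^1] = 2[Y]$.

Finally, in $K_0(\mathrm{Var}/S)$, the set $U$ differs from a resolution of $X$ by a combination of smooth projective varieties that map to proper closed subsets of $X$.
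\end{proof}

\section{Projective duality for quantum cohomology}\label{s.duality}

In this section we define the Radon transform of an atom and prove Theorem~\ref{t.intro2}.

\subsection{The Radon transform}

Let $P = \PP(V)$ have dimension $N \geq 1$. Let $I \subset P \times P^\vee$ be the incidence divisor, with its smooth projections $\pi$ to $P$ and $\pi'$ to $P^\vee$. Define
\[
R = \pi'_*\pi^* \colon \At(P) \to \At(P^\vee), \qquad R' = \pi_*\pi'^* \colon \At(P^\vee) \to \At(P).
\]
Thus $R[Y]$ is the class of the universal hyperplane section of $Y$. Both maps preserve effective classes, and both are linear over $\At(\pt)$. Lemma~\ref{l.bundle} gives $R[P] = N[P^\vee]$.

\begin{lemma}\label{l.constant}
The map $c \mapsto c \times [P]$ is an injection from atoms over a point to atoms over $P$ of dimension $N$.
\end{lemma}

\begin{proof}
Restriction to a fiber of $Y \times P \to P$ gives a smooth map $D(Y \times P/P) \to D(Y/\pt)$, covered by a surjection of algebras. The kernel is generated by the hyperplane class of $P$. By the divisor equation this class acts by cup product, so the kernel is nilpotent. Hence the spectrum $\Sigma$ of $Y \times P \to P$ is pulled back from that of $Y$, and simple summands go to simple summands. Restriction to a general point of $P$ recovers $c$.
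\end{proof}

We call the atoms $c \times [P]$ \emph{constant}. If $X \subsetneq P$, then $a_X$ has dimension less than $N$ and is not constant.

Choose representatives of $a, b \in \At(P)$. For general $\gamma \in \GL(V)$, set
\[
\langle a, b\rangle = \Gamma(a \cdot \gamma_*b).
\]
We use the same $\gamma$ on $P^\vee$. The pairing depends on $\gamma$, and identities involving it are asserted for general $\gamma$, as in Remark~\ref{r.general}. By \eqref{e.projection},
\[
\langle a, c \times [P]\rangle = \Gamma(a)\,c, \qquad \langle a, [\PP(L)]\rangle = \Gamma\big(a|_{\PP(\gamma L)}\big).
\]

\begin{theorem}\label{t.duality}
For each non-constant atom $a$ over $P$, there are a unique non-constant atom $a^\natural$ over $P^\vee$ and a unique effective class $c(a) \in \At(\pt)$ such that
\begin{equation}\label{e.radon}
Ra = a^\natural + c(a) \times [P^\vee].
\end{equation}
We have $a^{\natural\natural} = a$. Put $\zeta(a) = \Gamma(a) - c(a)$. Then:
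\begin{enumerate}
\item $\Gamma(a) + \Gamma(a^\natural) = (N+1)\zeta(a)$. In particular $\zeta(a)$ is effective.
\item For a general subspace $L \subset V$ of codimension $d$, with $1 \leq d \leq N$,
\[
\Gamma\big(a|_{\PP(L)}\big) - \Gamma\big(a^\natural|_{\PP(L^\perp)}\big) = \Gamma(a) - d\,\zeta(a).
\]
\item For non-constant atoms $a$ and $b$,
\[
(N+1)\langle a, b\rangle - \Gamma(a)\Gamma(b) = (N+1)\langle a^\natural, b^\natural\rangle - \Gamma(a^\natural)\Gamma(b^\natural).
\]
\end{enumerate}
\end{theorem}

\begin{example}
The dual of $a_X$ need not be the principal atom of the classical dual variety. If $X \subset \PP^2$ is a smooth conic, its universal hyperplane section is the double cover $\PP^1 \times \PP^1 \to P^\vee$ branched along the dual conic. No curve is contracted, so this cover is a single atom, and it equals $a_X^\natural$. Here $\zeta(a_X) = 2 \cdot \one$, and part (1) reads $2 + 4 = 3 \cdot 2$.
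\end{example}

\subsection{The proof of Theorem~\ref{t.duality}}

The point of the next proposition is that it holds for each individual atom, and not only for the classes of whole varieties.

\begin{proposition}\label{p.inversion}
For all $a, b \in \At(P)$,
\begin{align}
R'Ra &= a + (N-1)\,\Gamma(a) \times [P], \label{e.inversion} \\
\langle Ra, Rb\rangle &= \langle a, b\rangle + (N-1)\,\Gamma(a)\Gamma(b). \label{e.plancherel}
\end{align}
\end{proposition}

\begin{proof}
Let $W = I \times_{P^\vee} I$ be the smooth variety of pairs of points together with a hyperplane containing both. The projection $w \colon W \to P \times P$ is a $\PP^{N-1}$-bundle over the diagonal $\Delta$ and a $\PP^{N-2}$-bundle over its complement. Both bundles are Zariski locally trivial. By Proposition~\ref{p.measure},
\begin{equation}\label{e.kernel}
[W] = [\Delta] + (N-1)[P \times P] \quad \text{in } \At(P \times P).
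\end{equation}
Fix a derivation of \eqref{e.kernel} from finitely many relations. The three varieties in \eqref{e.kernel} are invariant under the diagonal action of $\GL(V)$. So translating the derivation by any $\delta \in \GL(V)$ gives another derivation of the same identity.

Let $a$ be a summand of $Y \to P$. By Lemma~\ref{l.formal} and \eqref{e.projection},
\[
R'Ra = \pr_{2*}w_*w^*\pr_1^*a = \pr_{2*}\big(\pr_1^*a \cdot [W]\big).
\]
A variety over $P \times P$ is transversal to $Y \times P$ exactly when its first projection is transversal to $Y$. By Kleiman's theorem, for general $\delta$ this holds for every variety in the translated derivation. Proposition~\ref{p.natural} therefore lets us substitute \eqref{e.kernel}. We obtain
\[
R'Ra = \pr_{2*}\big(\Delta_*a + (N-1)\pr_1^*a\big),
\]
which is \eqref{e.inversion}.

Now let $b$ be a summand of $Y' \to P$. The transform $R$ commutes with $\gamma_*$. Base change along the diagonal of $P^\vee$ gives
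\[
\langle Ra, Rb\rangle = \Gamma\big(w^*(a \times \gamma_*b)\big) = \Gamma\big((a \times \gamma_*b) \cdot [W]\big).
\]
If $(\gamma, \delta)$ is general, then so is $(\delta^{-1}, \delta^{-1}\gamma) \in \GL(V)^2$. By Kleiman's theorem on $P \times P$, the variety $Y \times \gamma Y'$ is then transversal to the derivation translated by $\delta$. Substituting \eqref{e.kernel} gives \eqref{e.plancherel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.duality}]
The maps $R$ and $R'$ preserve the spans of the constant atoms. They therefore induce maps between the quotients, which are free on the non-constant atoms. By \eqref{e.inversion} and its analogue for $P^\vee$, the induced maps are mutually inverse.

Each of them sends a basis element to a nonempty sum of basis elements. If the image of $a$ had two or more terms, so would its image under the inverse, which is $a$ itself. Hence the two maps are mutually inverse bijections of the bases. This proves \eqref{e.radon} and $a^{\natural\natural} = a$.

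(1) Take $b = [P]$ in \eqref{e.plancherel}. This gives $N\,\Gamma(Ra) = N^2\,\Gamma(a)$, so
\begin{equation}\label{e.gamma}
\Gamma(Ra) = N\,\Gamma(a).
\end{equation}
On the other hand, $\Gamma(Ra) = \Gamma(a^\natural) + (N+1)c(a)$ by \eqref{e.radon}. Comparing the two gives (1).

(2) Let $l = \dim L = N + 1 - d$. A hyperplane meets $\PP(L)$ in a $\PP^{l-1}$ if it lies in $\PP(L^\perp)$, and in a $\PP^{l-2}$ otherwise. By Proposition~\ref{p.measure},
\[
R[\PP(L)] = (l-1)[P^\vee] + [\PP(L^\perp)].
\]
Take $b = [\PP(L)]$ in \eqref{e.plancherel}, and rename $\gamma L$ as $L$. Using \eqref{e.radon} and \eqref{e.gamma}, we find
\[
(l-1)N\,\Gamma(a) + \Gamma\big(a^\natural|_{\PP(L^\perp)}\big) + d\,c(a) = \Gamma\big(a|_{\PP(L)}\big) + (N-1)l\,\Gamma(a).
\]
Since $(l-1)N - (N-1)l = 1 - d$, this is (2).

(3) The symmetric bilinear expression $(N+1)\langle x, y\rangle - \Gamma(x)\Gamma(y)$ vanishes if $x$ or $y$ is constant. So it takes the same value on $(a^\natural, b^\natural)$ as on $(Ra, Rb)$. By \eqref{e.plancherel} and \eqref{e.gamma}, the latter value is
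\[
(N+1)\langle a, b\rangle + (N^2 - 1)\Gamma(a)\Gamma(b) - N^2\,\Gamma(a)\Gamma(b). \qedhere
\]
\end{proof}

\section{Seiberg-like duality for determinantal and Pfaffian varieties}\label{s.matrices}

In this section we compute the principal atoms of rank loci and their duals. Theorem~\ref{t.duality} produces atoms in a resolution, and Lemma~\ref{l.length} shows that there are no others.

\subsection{Rank loci and their sections}

We treat two cases together.
\begin{itemize}
\item $V = \Hom(\CC^m, \CC^n)$ with $m \geq n$, and $G = \GL_m \times \GL_n$. The orbit $O_k \subset P$ consists of the matrices of rank $k$.
\item $V = \Lambda^2\CC^m$ with $n = \lfloor m/2 \rfloor$, and $G = \GL_m$. The orbit $O_k \subset P$ consists of the matrices of rank $2k$.
\end{itemize}
In both cases $1 \leq k \leq n$, and $X_k$ is the closure of $O_k$. The space $V^\vee$ is of the same kind, and we mark the corresponding objects on $P^\vee$ with a prime. Write $a_k$ and $a'_k$ for the principal atoms of $X_k$ and $X'_k$.

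\begin{theorem}\label{t.matrices}
Let $1 \leq k \leq n-1$. Then $a_k^\natural = a'_{n-k}$.

Let $L \subset V$ be a general subspace of codimension $d$, with $0 < d < \dim V$, and set $X = X_k \cap \PP(L)$ and $X' = X'_{n-k} \cap \PP(L^\perp)$. Then:
\begin{enumerate}
\item The state spaces of $a_X$ and $a_{X'}$ are isomorphic to $\IH^*(X, \KK)$ and $\IH^*(X', \KK)$.
\item We have
\[
\QH(X) - \QH(X') = \binom{n}{k}\Big(\frac{k \dim V}{n} - d\Big) \cdot \one.
\]
\end{enumerate}
\end{theorem}

\begin{example}
Take skew-symmetric matrices and $k = 1$, so that $X_1 = \Gr(2, m)$.

For $m = d = 6$, the variety $X$ is a K3 surface and $X'$ is a Pfaffian cubic fourfold. The theorem gives $\QH(X') = \QH(X) + 3 \cdot \one$.

For $m = d$ odd, $X$ is a smooth Calabi--Yau variety of dimension $m - 4$. Its partner $X'$ is singular when $m \geq 11$ \cite{BL}. The generic transversal singularity is the cone over $\Gr(2,5)$, which has no crepant resolution. The theorem gives $\QH(X') = \QH(X)$, so the theory defined in Section~\ref{s.singular} for $X'$ agrees with the ordinary quantum cohomology of $X$.
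\end{example}

\subsection{The proof of Theorem~\ref{t.matrices}}

Let $\Gr$ be $\Gr(k, n)$ in the first case and $\Gr(2k, m)$ in the second. Define
\[
Y_k = \{(U, [x]) \in \Gr \times P \mid \operatorname{im} x \subset U\}.
\]
This is a projective bundle over $\Gr$. The projection $f_k \colon Y_k \to P$ resolves $X_k$, and its fibers are Grassmannians.

Normalize $\IC(X_j)$ to be the constant sheaf in degree zero on $O_j$, and let $\varphi_j$ be its stalkwise Euler characteristic. By \cite{LR},
\begin{equation}\label{e.binomial}
\varphi_k|_{O_j} = \binom{n-j}{k-j},
\end{equation}
where the right side is zero for $j > k$.

The stabilizers of the orbits are connected. So the summands of $Rf_{k*}\CC$ are shifts of the complexes $\IC(X_j)$, say with total multiplicities $m_{kj}$, where $m_{kk} = 1$. The shifts are even, because the fibers of $f_k$ have no odd cohomology. Hence
\begin{equation}\label{e.multiplicity}
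f_{k*}1 = \sum_{j=1}^k m_{kj}\,\varphi_j, \qquad \ell(f_k) = \sum_{j=1}^k m_{kj}.
\end{equation}

We use $\Gamma$ and $R$ for constructible functions as well, with pushforward given by integration against the Euler characteristic. Put $\chi_k = \binom{n-1}{k-1}\dim V$.

\begin{lemma}\label{l.functions}
For $1 \leq k \leq n-1$, we have $\Gamma\varphi_k = \chi_k$ and
\[
R\varphi_k = \varphi'_{n-k} + \chi_k - \binom{n}{k}.
\]
\end{lemma}

\begin{proof}
The Euler integral of a torus-invariant function equals its integral over the fixed locus. The diagonal torus of $G$ fixes only the $\dim V$ coordinate points of $P$, which lie in $O_1$. With \eqref{e.binomial}, this gives the first formula.

Let $\xi \in O'_i$ be in standard form. It is the sum of $i$ coordinate functions, namely $\sum_{a \leq i} x_{aa}$ or $\sum_{a \leq i} x_{2a-1,2a}$. The stabilizer of $\xi$ in the diagonal torus acts trivially on these $i$ coordinates, and with distinct nontrivial weights on the others. Its fixed locus in the hyperplane $\xi = 0$ therefore consists of $\dim V - i$ coordinate points, together with the hyperplane in $\PP^{i-1}$ where the coordinates sum to zero.

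On the latter, consider the stratum where a given set of $j \geq 2$ coordinates is nonzero and the rest vanish. It lies in $O_j$ and has Euler characteristic $(-1)^j$. Thus
\begin{align*}
R\varphi_k(\xi) &= (\dim V - i)\binom{n-1}{k-1} + \sum_{j \geq 2} (-1)^j \binom{i}{j}\binom{n-j}{k-j} \\
&= \chi_k - \binom{n}{k} + \sum_{j \geq 0} (-1)^j \binom{i}{j}\binom{n-j}{k-j}.
\end{align*}
By inclusion--exclusion the last sum is $\binom{n-i}{k}$, which is the value of $\varphi'_{n-k}$ on $O'_i$.
\end{proof}

Define a homomorphism $\kappa$ from $G$-invariant constructible functions on $P$ to $\At(P)$ by sending the indicator function of $O_j$ to $\mu(O_j)$. Define $\kappa'$ on $P^\vee$ in the same way.

\begin{lemma}\label{l.kappa}
We have $[Y_k] = \kappa(f_{k*}1)$. For every invariant function $\varphi$,
\[
R\kappa(\varphi) = \kappa'(R\varphi), \qquad \Gamma\kappa(\varphi) = (\Gamma\varphi) \cdot \one.
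\]
\end{lemma}

\begin{proof}
Suppose a torus acts on a variety $F$ with finitely many fixed points. The complement of the fixed points is a finite disjoint union of varieties of the form $F' \times \CC^*$. So in the Grothendieck ring, $F$ is congruent to its Euler characteristic modulo $[\mathbb A^1] - 1$. Applying this to the orbits $O_j$ proves the formula for $\Gamma$.

Next let $F \subset \Gr \times P$ be closed and $G$-invariant. Over any field containing $\CC$, a matrix can be put in standard form by an element of $G$ defined over that field. So $F$ is piecewise a product over each $O_j$. The stabilizer of the standard matrix contains a torus with finitely many fixed points on $\Gr$. Therefore $\mu(F)$ is obtained by applying $\kappa$ to the function given by the Euler characteristics of the fibers. This proves $[Y_k] = \kappa(f_{k*}1)$. The same argument applies over $P^\vee$.

The universal hyperplane section of $Y_k$ maps to $\Gr \times P^\vee$. It is a Zariski locally trivial projective bundle over the closed invariant set where $\xi$ vanishes on the fiber of $Y_k \to \Gr$, and also over the complement of this set. Hence $R[Y_k] = \kappa'(R(f_{k*}1))$. The functions $f_{k*}1$, for $1 \leq k \leq n$, form a basis of the invariant functions, so $R\kappa = \kappa'R$.
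\end{proof}

\begin{proposition}\label{p.ic}
For $1 \leq k \leq n-1$,
\[
a_k = \kappa(\varphi_k), \qquad a_k^\natural = a'_{n-k} = \kappa'(\varphi'_{n-k}).
\]
Moreover $\Gamma(a_k) = \chi_k \cdot \one$ and $\zeta(a_k) = \binom{n}{k} \cdot \one$.
\end{proposition}

\begin{proof}
We use induction on $k$. By \eqref{e.multiplicity}, Lemmas~\ref{l.functions} and \ref{l.kappa}, and the inductive hypothesis,
\begin{align}
[Y_k] &= \kappa(\varphi_k) + \sum_{j<k} m_{kj}\,a_j, \label{e.Yk} \\
R[Y_k] &\equiv \kappa'(\varphi'_{n-k}) + \sum_{j<k} m_{kj}\,a_j^\natural \label{e.RYk}
\end{align}
modulo constant atoms. By Proposition~\ref{p.measure}, the class $\kappa'(\varphi'_{n-k})$ equals $a'_{n-k}$ plus a combination of atoms of smaller dimension. For $j < k$, it therefore does not involve $a_j^\natural = a'_{n-j}$.

So $a_j^\natural$ has coefficient $m_{kj}$ in \eqref{e.RYk}. By Theorem~\ref{t.duality}, the atom $a_j$ has coefficient $m_{kj}$ in $[Y_k]$. Together with the principal atom $a_k$, this accounts for $\ell(f_k)$ atoms of $[Y_k]$. By Lemma~\ref{l.length} there are no others. Comparing with \eqref{e.Yk} gives $a_k = \kappa(\varphi_k)$.

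Lemmas~\ref{l.functions} and \ref{l.kappa} now give $\Gamma(a_k) = \chi_k \cdot \one$ and
\[
Ra_k = \kappa'(\varphi'_{n-k}) + \Big(\chi_k - \binom{n}{k}\Big)[P^\vee].
\]
The first term on the right involves only atoms of dimension less than $N$, and these are not constant. By \eqref{e.radon}, that term is the single atom $a_k^\natural$. Since it contains $a'_{n-k}$, it equals $a'_{n-k}$. The second term gives $c(a_k)$, and hence $\zeta(a_k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.matrices}]
The identity $a_k^\natural = a'_{n-k}$ is part of Proposition~\ref{p.ic}. We use a subscript $L$ for intersection with $\PP(L)$. For general $L$, the variety $X_{j,L}$ is irreducible, finite or empty, and $Y_{j,L}$ resolves it. We claim that
\begin{equation}\label{e.restriction}
a_k|_{\PP(L)} = a_{X_{k,L}}.
\end{equation}

Assume this for smaller $k$. Restricting \eqref{e.Yk} gives
\[
[Y_{k,L}] = a_k|_{\PP(L)} + \sum_{j<k} m_{kj}\,a_{X_{j,L}}.
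\]
The atoms in the sum have dimension less than $\dim X_{k,L}$. So the effective class $a_k|_{\PP(L)}$ contains $a_{X_{k,L}}$.

Since $\PP(L)$ is transversal to the orbits, $\IC(X_j)$ restricts to $\IC(X_{j,L})$. The length of $Y_{k,L} \to \PP(L)$ is therefore $\sum_{j \leq k} m_{kj}\nu_j$, where $\nu_j$ is the number of components of $X_{j,L}$. This is the number of atoms we have already found. Lemma~\ref{l.length} now proves \eqref{e.restriction}, and shows that the state space of $a_X$ is $\IH^*(X, \KK)$. The same argument applies on $P^\vee$, which completes the proof of (1).

By \eqref{e.restriction} and Proposition~\ref{p.ic},
\[
\QH(X) = \Gamma\big(a_k|_{\PP(L)}\big), \qquad \QH(X') = \Gamma\big(a_k^\natural|_{\PP(L^\perp)}\big).
\]
By Theorem~\ref{t.duality}(2), their difference is $\big(\chi_k - d\binom{n}{k}\big) \cdot \one$. Since $\chi_k = \frac{k}{n}\binom{n}{k}\dim V$, this is (2).
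\end{proof}

\end{document}
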